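\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\jp}[1]{\langle #1\rangle}
\begin{document}
\title{Universality of the localization length in anisotropic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that anisotropic hopping does not change the growth of the localization length near the band edge of the weakly disordered three-dimensional Anderson model. After a rescaling of the energy and of the three axes, the localization lengths of the infinite system are given by a single function of one variable, up to an error $W^c$. This function is the same for weakly coupled planes, weakly coupled chains and the isotropic lattice, and for all three directions. The result holds until the rescaled length reaches $W^{-c}$. A power-law divergence therefore appears with the same exponent $\nu$ for every anisotropy and orientation, over a number of decades that tends to infinity as the disorder $W$ tends to zero. The value of $\nu$ is not determined.
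\end{abstract}

The metal-insulator transition (MIT) of the three-dimensional Anderson model \cite{And} with anisotropic hopping has been examined by the transfer-matrix method (TMM) and by energy-level statistics (ELS) \cite{Zam,MRSU,MRS}. Milde, R\"omer and Schreiber \cite{MRS} obtained $\nu=1.6\pm0.3$ and concluded that anisotropy leaves the exponent unchanged. Their TMM value $1.62\pm0.07$ agrees with the later isotropic value $1.571\pm0.008$ \cite{SO}. The analytical support for this universality is the observation of W\"olfle and Bhatt \cite{WB} that anisotropy can be scaled out of the perturbation theory for the conductivity. Rigorous work has given the bound $\nu\ge2/3$ for a finite-size correlation length \cite{CCFS} and localization up to a distance $W^{4-o(1)}$ from the shifted band edge \cite{Elg}. A recent preprint gives absolutely continuous spectrum for the isotropic model at weak disorder \cite{OAI}. We know of no theorem that identifies the diverging localization lengths of two different lattice models. Here we prove one, non-perturbatively and in infinite volume.

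The question also matters for experiments that cross the MIT by uniaxial stress \cite{Waf}, since stress changes the anisotropy. Our answer has a limited range. It concerns the band edge at small $W$, whereas the simulations of \cite{MRS} were made at large $W$. It follows the length over a range that grows as a small power of $1/W$, and it does not control the last approach to the critical point at fixed $W$. We do not prove that a divergence occurs in the energy window considered. The theorem itself assumes neither a transition nor a scaling hypothesis.

We consider the Hamiltonian
\begin{equation}
 H=\sum_{i\ne j}t_{ij}|i\rangle\langle j|+\sum_i\epsilon_i|i\rangle\langle i|
\end{equation}
on $\mathbb Z^3$, with independent $\epsilon_i$ uniform in $[-W/2,W/2]$ and fixed nearest-neighbor hoppings $t_x,t_y,t_z\in(0,1]$. Coupled planes have $(t_x,t_y,t_z)=(1,1,1-\gamma)$, and coupled chains have $(1-\gamma,1-\gamma,1)$. Multiplication by $(-1)^{x+y+z}$ reverses the sign of the hopping. We take it negative and work at the lower band edge. Put
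\begin{equation}
 a=\frac{W^2}{12\sqrt{t_xt_yt_z}},\qquad a_j=\frac a{\sqrt{t_j}},
\end{equation}
and place the sites on the lattice $a_x\mathbb Z\times a_y\mathbb Z\times a_z\mathbb Z$. We write $\int f=a_xa_ya_z\sum f$. For the six bond vectors $e$ let
\[
 \partial_ef(x)=\frac{f(x+e)-f(x)}{|e|},\quad
 \nabla f\cdot\nabla g=\tfrac12\sum_e\partial_ef\,\partial_eg,\quad
 \Delta f=\sum_e\frac{\partial_ef}{|e|}.
\]
With $E_*=-2\sum_jt_j-a^2C$, where $C$ is fixed below, we have
\begin{equation}
 \cH:=a^{-2}(H-E_*)=-\Delta+V+C,\qquad V=a^{-2}\epsilon_i .
\end{equation}
The variance of $V$ is $1/(a_xa_ya_z)$, so $V$ is a discrete white noise of unit strength. The rescaled energy $\lambda$ is defined by $E=E_*+a^2\lambda$.

To define the localization lengths, tile the lattice by cells with $\lfloor1/a_j\rfloor$ sites in direction $j$. The cell labeled $v\in\mathbb Z^3$ approximates $v+[0,1)^3$. Let $\chi_v$ project onto it, and let $|v|=\max_j|v_j|$. With $G=(\cH-z)^{-1}$ and $z=\lambda+i\eta$, set $\tau(0)=1$ and
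\[
 \tau(v)=\sup_{0<\eta\le1}\E\min\{1,\|\chi_0G\chi_v\|\}\qquad(v\ne0).
\]
For $1\le q\le100$ define
\begin{equation}
 \xi_{j,q}=\Big(\frac{\sum_v|v_j|^q\tau(v)}{\sum_v\tau(v)}\Big)^{1/q},
 \qquad \xi=\max_j\xi_{j,100},
\end{equation}
with the value $\infty$ if a sum diverges. For $q=2$ this is a second-moment correlation length. In lattice constants it equals $\lfloor\sqrt{t_j}/a\rfloor\,\xi_{j,q}$. We call $E$ \emph{localized} if, for some $s\in(0,1)$, $\E|G(x,y)|^s$ decays exponentially in $|x-y|$, uniformly in $\eta$.

\begin{theorem}
There are a number $c>0$ and functions $\Xi_q:\mathbb R\to[0,\infty]$, all independent of the hoppings and of $W$, with the following property. For every $(t_x,t_y,t_z)$ and all sufficiently small $W$ there is an energy
\begin{equation}\label{Estar}
 E_*=-2\sum_jt_j-\frac{W^2}{12}\int_{[-\pi,\pi]^3}\frac{(2\pi)^{-3}\,d^3k}{2\sum_jt_j(1-\cos k_j)}+O(W^{4-o(1)})
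\end{equation}
such that, if $|\lambda|\le a^{-c}$ and $\min\{\xi,\Xi_{100}(\lambda)\}\le a^{-c}$, then $E=E_*+a^2\lambda$ is localized and
\begin{equation}\label{main}
 |\xi_{j,q}-\Xi_q(\lambda)|\le a^c\qquad(j=x,y,z;\ 1\le q\le100).
\end{equation}
The functions $\Xi_q$ are finite for all sufficiently negative $\lambda$.
\end{theorem}

Two consequences are immediate. First, whenever the theorem applies and $\Xi_q\ge1$, the lengths in lattice constants have the ratio $\sqrt{t_j/t_k}\,(1+O(a^c))$. The ratio of the perpendicular to the parallel length thus stays at $\sqrt{1-\gamma}$ while both grow. Conversely, where $\Xi_{100}=\infty$, every anisotropic model has $\xi>a^{-c}$.

Second, suppose that $\Xi_q$ and $\Xi_{100}$ are comparable to $(\lambda_c-\lambda)^{-\nu}$ just below some $\lambda_c$, as one-parameter scaling predicts. Then $\xi_{j,q}=\Xi_q(\lambda)(1+O(a^c))$ down to $\lambda_c-\lambda=a^{c/2\nu}$. At that point
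\[
 \frac{\log\xi_{j,q}}{\log[1/(\lambda_c-\lambda)]}\longrightarrow\nu\qquad(W\to0)
\]
for every $\gamma<1$, both geometries and each direction $j$.

The proof compares every lattice model with one continuum operator in a large box, and then passes to infinite volume. The continuum operator with white-noise potential was constructed in \cite{Lab,GUZ,MvZ}, and a two-dimensional lattice limit is proved in \cite{CGP}. We borrow the exponential transformation of \cite{HL,GUZ,MvZ} and the use of a Poincar\'e inequality for the stochastic estimates \cite{LOTT}. The passage to infinite volume is a multiscale analysis \cite{FS,vDK}, started from an infinite-volume moment as in \cite{GK}. What has to be added is a rate of convergence in boxes of growing size, and a starting step whose losses are smaller than this rate.

Implicit constants may depend on the $t_j$, while exponents written $O(1)$ are absolute. An event has \emph{high probability} if it fails with probability $O(a^D)$ for every $D$. We write $X\prec Y$ if, for every $\kappa>0$, $|X|\le a^{-\kappa}Y$ holds with high probability, simultaneously at all sites of a given cube of side $1/a$.

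We first remove the roughness of the potential. Let $\delta=a^\beta$, with $\beta$ in a compact subset of $(0,1/2)$. Put $\mu=\delta^{-2}$, $\cK=(\mu-\Delta)^{-1}$ and
\begin{equation}\label{u}
 u_1=-\cK V,\quad u_2=\cK(|\nabla u_1|^2-c_\delta),\quad u_3=2\cK(\nabla u_1\cdot\nabla u_2),
\end{equation}
where $c_\delta=\E|\nabla u_1|^2$. Let $u=u_1+u_2+u_3$. Fix a smooth, even, compactly supported function $0\le m_0\le1$ that equals $1$ near the origin, and put $m(k)=m_0(\delta^{12}k)$. Let $\tilde u$ be defined like $u$, including the centering constant, from the potential $\tilde V$ obtained by applying the Fourier multiplier $m$ to $V$.

\begin{lemma}\label{moments}
We have $u_n\prec\delta^{n/2}$, $\partial_eu_2\prec1$ and $\partial_eu_3\prec\delta^{1/2}$. For $f=u_1$ and $f=\partial_eu_3$ we have $f(x)-f(y)\prec|x-y|^{1/2}$. If $\delta^{12}\ge a^{1/2}$, then $u-\tilde u\prec\delta^3$.
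\end{lemma}

\begin{proof}
Momenta lie in the Brillouin zone and are added modulo the reciprocal lattice. Let $\jp k=\delta^{-1}+|k|$, and let $\omega(k)\asymp|k|^2$ be the symbol of $-\Delta$. The symbol of $\partial_e\cK$ is $A_e(k)=(e^{ik\cdot e}-1)/[|e|(\mu+\omega(k))]$. It satisfies
\begin{equation}\label{A}
 |A_e(k)|\lesssim\jp k^{-1},\quad|\mathrm{Re}\,A_e|\lesssim a,\quad
 |A_e(p+k)-A_e(p)|\lesssim\frac{\jp k}{\jp p\jp{p+k}} .
\end{equation}
The last bound follows from $|\nabla A_e(p)|\lesssim\jp p^{-2}$ if $|k|\le\jp p/2$, and from the first bound otherwise. We omit powers of $\log(1/a)$ in this proof and use
\begin{equation}\label{conv}
 \int\jp p^{-\alpha}\jp{k-p}^{-\alpha'}dp\lesssim\jp k^{3-\alpha-\alpha'}
 \qquad(0<\alpha,\alpha'\le3<\alpha+\alpha').
\end{equation}

All quantities to be estimated are polynomials $Y$ of degree at most three in $V$. Under a log-concave law, all moments of such a polynomial are controlled by its second moment, with constants independent of the number of variables \cite{CW}. By Markov's inequality and a union bound it suffices to estimate $\E|Y|^2$. Three applications of the Poincar\'e inequality for the uniform product law give
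\[
 \E|Y|^2\lesssim\sum_{l=0}^3\|\E D^lY\|_{L^2}^2,
\]
where $D$ is the functional derivative with respect to $V$. For a centered stationary field $Y$, integrate the squared modulus of the Fourier transform of $\E D^lY(0)$ over $k_1+\dots+k_l=k$, and call the sum over $l$ of the results $S(k)$. The image of $Y$ under a Fourier multiplier $b$ then has second moment $\lesssim\int|b|^2S$.

We claim that the field to which $\cK$ is applied in the definition of $u_n$ has $S\lesssim\jp k^{1-n}$. This is clear for $n=1$. For $n=2$ only $l=2$ contributes, with a kernel bounded by $\jp{k_1}^{-1}\jp{k_2}^{-1}$, and \eqref{conv} applies. For $n=3$ the field is odd in $V$, so only $l=1,3$ contribute. Up to permutations, the kernel for $l=3$ is bounded by $\jp{k_1}^{-1}\jp{k_2+k_3}^{-1}\jp{k_2}^{-1}\jp{k_3}^{-1}$, and we apply \eqref{conv} twice. The kernel for $l=1$ is
\[
 -\sum_{e,e'}A_{e'}(k)\int A_e(-p)A_e(p+k)A_{e'}(p)\frac{dp}{(2\pi)^3}.
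\]
Write $A_e(p+k)=A_e(p)+[A_e(p+k)-A_e(p)]$. By \eqref{A}, the bracket contributes at most
\begin{equation}\label{loop}
 \int\jp p^{-3}\jp{p+k}^{-1}dp\lesssim\jp k^{-1}.
\end{equation}
In the other term, the symmetry $p\to-p$ replaces $A_{e'}(p)$ by its real part. The integral is then $O(1)$ and is the same for $e'$ and $-e'$. Since $A_{e'}(k)+A_{-e'}(k)=2\,\mathrm{Re}\,A_{e'}(k)$, this term is $O(a)\lesssim\jp k^{-1}$. The claim follows.

Thus $\E u_n^2\lesssim\int\jp k^{-3-n}\lesssim\delta^n$ and $\E(\partial_eu_n)^2\lesssim\int\jp k^{-1-n}$. The increments of $u_1$ and $\partial_eu_3$ have second moment $\lesssim\int\min\{1,|k|^2|x-y|^2\}\jp k^{-4}\lesssim|x-y|$.

For $\tilde u$, each momentum carried by the potential receives a factor $m$, and $|1-m(k)|\lesssim\delta^3\jp k^{1/4}$. The integrals in \eqref{conv} and \eqref{loop} still converge with this additional power on one momentum. The $O(a)$ term is itself $\lesssim\delta^3\jp k^{-3/4}$, and its estimate is unchanged by the even factor $m(p)^2$. The differences of the three fields therefore have $S\lesssim\delta^6\jp k^{3/2-n}$. Integration against $\jp k^{-4}$ gives $\E(u-\tilde u)^2\lesssim\delta^6$.
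\end{proof}

For finitely supported $\varphi$ define
\[
 \mathcal F_u(\varphi)=\tfrac12\sum_e\int e^{u(x)+u(x+e)}|\partial_e\varphi|^2-\mu\int u\,e^{2u}|\varphi|^2 .
\]

\begin{lemma}\label{transform}
There is a deterministic constant $C_\delta$ with $C_\delta-c_\delta\prec1$ such that, simultaneously for all $\varphi$ supported in the given cube,
\[
 \langle e^u\varphi,(-\Delta+V+C_\delta)e^u\varphi\rangle-\mathcal F_u(\varphi)
 \prec\delta^{1/8}\big(\|\varphi\|^2+\delta^{3/2}\|\nabla\varphi\|^2\big).
\]
\end{lemma}

\begin{proof}
For $h=e^u$, summation by parts gives
\begin{equation}\label{gs}
 \langle h\varphi,-\Delta(h\varphi)\rangle
 =\tfrac12\sum_e\int h(x)h(x+e)|\partial_e\varphi|^2-\int h\,\Delta h\,|\varphi|^2 .
\end{equation}
Expand $\Delta h/h=\sum_e(e^{|e|\partial_eu}-1)/|e|^2$ to third order and use \eqref{u}. The result is $-\Delta h/h+V+c_\delta=-\mu u-Y$, with
\[
 Y=\sum_e\partial_eu_3\,\partial_eu_1+\sum_e\partial_{-e}w_e+Y',\qquad
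 w_e=-\tfrac1{12}|e|^2(\partial_eu)^3 .
\]
Here $Y'$ collects $|\nabla(u_2+u_3)|^2$ and the Taylor remainder. Since $\partial_eu\prec a^{-1/2}$, we have $w_e\prec a^{1/2}$ and $Y'\prec1$.

Call a field $f$ \emph{regular} if $f\prec\delta^{1/2}$ and $f(x)-f(y)\prec|x-y|^{1/2}$. By Lemma~\ref{moments}, the fields $u_1$, $h^2-1$, $h^2\partial_eu_3$ and $w_e$ are regular. Let $M_r$ average over a centered lattice box of side comparable to $r$. Take $r=\delta,\delta/2,\dots$, ending with the identity at $r\asymp a$. A regular field is the sum of $f_\delta=M_\delta f$ and the fields $f_r=(M_r-M_{2r})f$, and these satisfy $f_r\prec r^{1/2}$ and $\partial_ef_r\prec r^{-1/2}$. If $g$ is also regular, then $g_{r'}\partial_ef_r\prec1$ for $r'\le r$. For $r'>r$ we write
\[
 g_{r'}\partial_ef_r=\partial_e(g_{r'}f_r)-f_r(\cdot+e)\,\partial_eg_{r'},
\]
where $g_{r'}f_r\prec\delta$ and the last term is $\prec1$. There are $O(\log^2(1/a))$ pairs of scales. Applying this to the terms of $h^2Y$, with $h^2=1+(h^2-1)$ in front of $\partial_{-e}w_e$, we obtain stationary fields with
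\[
 h^2Y=R+\sum_e\partial_eF_e,\qquad R\prec1,\quad F_e\prec\delta .
\]

Let $\hat R$ be $R$ clipped to $[-\delta^{-0.01},\delta^{-0.01}]$, so that $\hat R=R$ with high probability. Set $C_\delta=c_\delta+\E\hat R$. The error to be estimated is
\[
 \int|\varphi|^2\Big(h^2\,\E\hat R-R-\sum_e\partial_eF_e\Big).
\]
The last term is $\prec\delta\|\varphi\|\|\nabla\varphi\|$, and $(h^2-1)\E\hat R\prec\delta^{1/2}$. Replacing $R$ by $M_rR$ with $r=\delta^{0.9}$ costs $\prec\delta^{0.9}\|\varphi\|\|\nabla\varphi\|$.

The kernel of $\cK$ decays exponentially on the scale $\delta$, and $|V|\lesssim a^{-3/2}$. With high probability, $\hat R(x)$ therefore agrees to all orders in $a$ with its conditional expectation given the potential within distance $\delta^{0.99}$ of $x$. Divide the averaging box into blocks of side $\delta^{0.99}$. These fall into boundedly many classes of independent blocks, so Hoeffding's inequality gives
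\[
 M_rR-\E\hat R\prec\delta^{-0.01}(\delta^{0.99}/r)^{3/2}=\delta^{1/8}.
\]
Finally, $\delta^{0.9}\|\varphi\|\|\nabla\varphi\|\le\delta^{0.15}(\|\varphi\|^2+\delta^{3/2}\|\nabla\varphi\|^2)$.
\end{proof}

We can now fix the energy $E_*$. Let $c_0=(2\pi)^{-3}\int dk/\omega$. Replacing $\omega$ by $k^2$ and extending the integral to $\mathbb R^3$ gives
\[
 c_0-c_\delta=\int\frac{\mu(\mu+2\omega)}{\omega(\mu+\omega)^2}\frac{dk}{(2\pi)^3}
 =\frac3{8\pi\delta}+O(a\mu).
\]
Hence $C'_\delta:=C_\delta+3/(8\pi\delta)$ satisfies $C'_\delta-c_0\prec1$.

Put $L_n=2^{2^n}$ and $\delta_n=L_n^{-10^4}$, and let $N$ be a large absolute constant, fixed in Lemma~\ref{compare}. A model has \emph{level} $n$ if $\delta_n^{2N}\le a\le\delta_n^N$. The isotropic model $X_n$ with $a=\delta_n^{2N}$ has both levels $n$ and $n+1$. Starting from $s_n=0$ at some large index, define
\[
 s_{n+1}=s_n+C'_{\delta_n}(X_n)-C'_{\delta_{n+1}}(X_n).
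\]
Then $|s_n|\le L_n^{o(1)}$. For a model of level $n$ we choose $C=C'_{\delta_n}+s_n$. The two choices for $X_n$ coincide, and $C-c_0\prec1$ gives \eqref{Estar}.

From now on $L=L_n$ and $\delta=\delta_n$, with $n$ large. Let $\zeta$ be Gaussian white noise on $\mathbb R^3$. Define $\bar u$ like $\tilde u$, but from $\zeta$ and with continuum operators, and put
\[
 U=\Delta\bar u+|\nabla\bar u|^2-\mu\bar u+\frac3{8\pi\delta}+s_n .
\]
Let $\Lambda_r$ be the union of the cells with $|v|\le r$. For $\Lambda=\Lambda_r$, let $\cH_\Lambda$ be the restriction of $\cH$ to $\Lambda$, and let $\cH^0_\Lambda=-\Delta+U$ on the corresponding continuum cube with Dirichlet conditions. Their resolvents are $G_\Lambda$ and $G^0_\Lambda$. The operator $\cH^0_\Lambda$ depends on the level, but not on the hoppings.

\begin{lemma}\label{compare}
Every model of level $n$ can be coupled to $\zeta$ so that, for $r\le1/\delta$, the following holds with high probability.

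(i) Corresponding eigenvalues of $\cH_\Lambda$ and $\cH^0_\Lambda$ differ by at most $\delta^{1/10}$ whenever one of them is below $1/\delta$.

(ii) If $|z|\le1/\delta$ and $z$ has distance at least $\delta^{1/25}$ from the spectrum of $\cH^0_\Lambda$, then
\[
 \big|\,\|\chi_vG_\Lambda\chi_{v'}\|-\|\chi_vG^0_\Lambda\chi_{v'}\|\,\big|\le\delta^{1/50}
 \qquad(|v|,|v'|\le r).
\]
\end{lemma}

\begin{proof}
Divide the lattice into blocks of side about $a^{1/2}$, each with about $a^{-3/2}$ sites. A normalized sum of $l$ bounded independent identically distributed variables has Wasserstein distance $O(l^{-1/2})$ from the Gaussian \cite{Gol}. We may thus couple the normalized block sums of $V$ to the block integrals of $\zeta$, independently for different blocks, with mean absolute difference $O(a^{3/4})$. The differences are centered and have bounded moments, so their variance is $O(a^{1/2})$ by H\"older's inequality.

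Freeze the smooth kernel of $m$ on each block and apply Rosenthal's inequality. It follows that $\tilde V$ and the mollified $\zeta$ differ by $a^{1/4}\delta^{-O(1)}$ in every moment, and so do their derivatives of any fixed order. All fields entering $\tilde u$ have frequencies $O(\delta^{-12})$. On this range the lattice and continuum multipliers, their derivatives, and the centering constants differ by $a\delta^{-O(1)}$. Using Sobolev's inequality for the suprema, we obtain on $\Lambda$
\begin{equation}\label{U}
 e^{-\tilde u}\Delta e^{\tilde u}-\mu\tilde u+\frac3{8\pi\delta}+s_n-U\prec a^{1/4}\delta^{-O(1)},
 \qquad\|U\|_{C^1}\prec\delta^{-O(1)}.
\end{equation}
We take $N$ so large that all errors of the form $a^{1/4}\delta^{-O(1)}$ in this proof are negligible.

Let $\tilde\cH=-\Delta+U$ on the lattice box. Put $T=e^{\tilde u-u}$, so that $T-1\prec\delta^3$. Lemma~\ref{moments} gives
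\[
 \mathcal F_u(\varphi)-\mathcal F_{\tilde u}(\varphi)\prec\delta\|\varphi\|^2+\delta^3\|\nabla\varphi\|^2 .
\]
By \eqref{gs} and \eqref{U}, $\mathcal F_{\tilde u}(\varphi)$ is the form of $\tilde\cH-3/(8\pi\delta)-s_n$ at $e^{\tilde u}\varphi$, up to a negligible error. Since $\mu\tilde u\prec\delta^{-3/2}$, the form of $P=\delta^{-0.01}+\delta^{3/2}\tilde\cH$ at $e^{\tilde u}\varphi$ dominates $\frac12(\|\varphi\|^2+\delta^{3/2}\|\nabla\varphi\|^2)$. Lemma~\ref{transform} now yields, for $|z|\le1/\delta$,
\[
 T^{-1}(\cH_\Lambda-z)T^{-1}=\tilde\cH-z+B,\qquad\|P^{-1/2}BP^{-1/2}\|\le\delta^{0.12}.
\]
By the min-max principle, the eigenvalues of $\cH_\Lambda$ and $\tilde\cH$ below $2/\delta$ differ by $O(\delta^{0.11})$. If $z$ has distance at least $d\le1$ from the spectrum of $\tilde\cH$, then $\tilde G=(\tilde\cH-z)^{-1}$ satisfies
\[
 \|P^{1/2}\tilde GP^{1/2}\|\lesssim\delta^{-0.01}/d,\qquad
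 \|\tilde GP^{1/2}\|^2\lesssim\delta^{-0.01}/d^2 .
\]
For $d\gtrsim\delta^{0.04}$ the Neumann series gives $\|G_\Lambda-\tilde G\|\lesssim\delta^{0.03}$.

It remains to compare $\tilde\cH$ with $\cH^0_\Lambda$. Identify the normalized Dirichlet sine modes of the two boxes by their indices, and let $\Pi$ project onto the modes with wave number at most $k_0$. Choose $b=\delta^{-O(1)}$ larger than $2\|U\|_\infty+1$. Since $\Pi$ commutes with $\Delta$, Schur's formula shows that each resolvent at $-b$ differs by $O(k_0^{-2})$ from that of the operator compressed by $\Pi$. Passing from $-b$ to $z$ multiplies such errors by $\delta^{-O(1)}$. They are therefore negligible if $k_0$ is a sufficiently large fixed power of $1/\delta$.

There are $\delta^{-O(1)}$ retained modes. On them, the matrices of $-\Delta$, $U$ and $\chi_v$ for the two boxes differ by $a\delta^{-O(1)}$, by Taylor's formula and comparison of Riemann sums with integrals. This proves (i). It also proves (ii), since for $A=\Pi A\Pi$
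\[
 \|\chi_vA\chi_{v'}\|=\|(\Pi\chi_v\Pi)^{1/2}A(\Pi\chi_{v'}\Pi)^{1/2}\| .\qedhere
\]
\end{proof}

Part (i) already compares the spectra used in ELS, on either side of a transition. An anisotropic box with sides proportional to $\sqrt{t_j}$ and an isotropic cube of the same rescaled size have the same low-lying eigenvalues, up to $2\delta^{1/10}$.

For the infinite system we need three further estimates. The usual lattice versions of the last two lose powers of $1/a$, which would exceed the accuracy of Lemma~\ref{compare}. Here the losses are only powers of $L$.

\begin{lemma}\label{tools}
Let $\Lambda=\Lambda_r$ with $r=O(L)$, and let $|\lambda|\le L$ and $0<\eta\le1$.

(i) With high probability $\cH_\Lambda\ge-2L^{0.4}$, and $\cH_\Lambda$ has $O(L^6)$ eigenvalues below $3L$.

(ii) For $\delta^{1/25}\le d\le1$, the probability that $\cH^0_\Lambda$ has an eigenvalue within $d$ of $\lambda$ is $O(d^{1/2}L^6)$.

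(iii) Assume $\cH_\Lambda\ge-L$. Let $\theta$ be real with $|\partial_e\theta|\lesssim1$, and let $S\subset\Lambda$ contain a unit neighborhood of the bonds on which $\theta$ varies. If $(\cH-z)\psi=(\cH-\bar z)\psi'=0$ on $S$, then
\[
 |\langle\psi',[\cH,\theta]\psi\rangle|\lesssim L\,\|1_S\psi\|\,\|1_S\psi'\| .
\]
\end{lemma}

\begin{proof}
(i) Apply Lemmas~\ref{moments} and \ref{transform} at the scale $\delta'=L^{-1/4}$. We have $C-C_{\delta'}-3/(8\pi\delta')\prec1$. With the corresponding $u\prec\delta'^{1/2}$, this gives
\[
 \langle e^u\varphi,\cH e^u\varphi\rangle\ge\tfrac12\|\nabla\varphi\|^2-L^{0.4}\|\varphi\|^2 .
\]
Both assertions follow by the min-max principle.

(ii) Adding a constant $s$ to $\zeta$ changes $\bar u$ by $-s/\mu$, and so adds $s$ to $U$. If $s\le1$ is added only on the tripled cube, this remains true on $\Lambda$ to all orders in $a$, with high probability, because the kernels decay rapidly. The law of $\zeta$ then changes by $O(sL^{3/2})$ in total variation. Let $p$ be the probability in question. For $0\le s\le d^{1/2}$, there is an eigenvalue within $2d$ of $\lambda+s$ with probability at least $p-O(d^{1/2}L^{3/2})$. Sum over the at least $d^{-1/2}/4$ disjoint windows with $s\in4d\,\mathbb Z$. By (i) and Lemma~\ref{compare}(i), the expected number of occupied windows is $O(L^6)$.

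(iii) The operator $e^{is\theta}(\cH_\Lambda+L)e^{-is\theta}$ is nonnegative. Expanding its hopping terms gives $\cH_\Lambda+L+is[\theta,\cH_\Lambda]+O(s^2)\ge0$. With $s=\pm1$ we obtain $\pm i[\theta,\cH_\Lambda]\le\cH_\Lambda+2L$. Choose a Lipschitz cutoff $\theta'$ supported inside $S$ and equal to one on the bonds where $\theta$ varies. Summation by parts and the equation give
\[
 \langle\theta'\psi,\cH\theta'\psi\rangle=\lambda\|\theta'\psi\|^2+O(\|1_S\psi\|^2),
\]
and likewise for $\psi'$. Apply the Cauchy--Schwarz inequality in the form of $\cH_\Lambda+2L$ to $\theta'\psi$ and $\theta'\psi'$.
\end{proof}

Call the cell $v$ \emph{$(r,p)$-good} if every solution of $(\cH-z)\psi=0$ on the cells within distance $r$ of $v$ satisfies
\[
 \|\chi_v\psi\|\le p\max_{|v'-v|\le r+1}\|\chi_{v'}\psi\| .
\]
This event depends only on the potential in the cells within distance $r$.

\begin{lemma}\label{msa}
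Suppose that, for every $\eta\in(0,1]$, the cell $0$ is $(L,L^{-10})$-good with probability at least $1-L^{-10}$. Then $E$ is localized. Moreover, for a radius $r=O(L)$ that depends only on the level,
\begin{gather}
 \sum_{|v|>r}|v|^{100}\tau(v)\lesssim L^{-97},\label{tail}\\
 \E\min\{1,\|\chi_0(G-G_{\Lambda_r})\chi_v\|\}\lesssim L^{-200}\qquad(|v|\le r).\label{vol}
\end{gather}
\end{lemma}

\begin{proof}
Let $J\ge100$ be a large absolute constant, and put $r_k=J^kL$ and $p_k=L^{-10\cdot2^k}$. We show by induction that $0$ is $(r_k,p_k)$-good with probability at least $1-p_k$. Write $r=r_k$ and $p=p_k$. Then $r\le p^{-1/10}$ and $a^{-1}\le p^{-O(1)}$, with an exponent independent of $J$.

By independence, the probability of three bad cells in $\Lambda_{(J-1)r}$ at mutual distances greater than $2r$ is $O((Jr)^9p^3)\le p^2/2$. Wegner's estimate \cite{Weg} bounds the probability of an eigenvalue within $d$ of $\lambda$ by $O(d)$ times the number of sites. Outside a further event of probability $p^2/2$, we therefore have $\|G_{\Lambda_\varrho}\|\le p^{-O(1)}$ for all $\varrho\le Jr$.

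Exclude both events. The radii $|v|$ of bad cells then lie in two intervals of length $4r$. So $[0,(J-1)r]$ contains an interval of length at least $(J-9)r/3$ that is free of them. Let $\varrho$ be an integer nearest to its midpoint, and let $\psi$ be a solution on $\Lambda_{Jr}$. Starting from any cell with $|v|=\varrho+1$, we can apply goodness $\lfloor J/20\rfloor$ times. On $\Lambda_\varrho$, $\psi$ equals $G_{\Lambda_\varrho}$ applied to a boundary term supported by these cells, with hopping $O(a^{-2})$. Hence
\[
 \|\chi_0\psi\|\le p^{\lfloor J/20\rfloor-O(1)}\max_{|v|\le Jr+1}\|\chi_v\psi\| .
\]
The factor is at most $p^2$ if $J$ is large. This completes the induction.

The a priori bound $\E|G(x,y)|^{1/2}\lesssim1$ holds for the matrix elements of $G$ and of every $G_\Lambda$, since $V$ has a bounded density \cite{AM}. It gives $\E\|\chi_{v'}G\chi_v\|^{1/2}\lesssim a^{-6}$. For $k$ at least an absolute constant $k_1$, it follows that
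\[
 \max_{|v'|\le r_k+1}\|\chi_{v'}G\chi_v\|\le p_k^{-1/2}
\]
outside an event of probability $p_k^{1/5}$, and likewise for $G_\Lambda$. If $|v|>r_k$, then $G\chi_vf$ is a solution on $\Lambda_{r_k}$, so $\tau(v)\lesssim p_k^{1/5}$. If $|v|\le r_k$, then $(G-G_{\Lambda_{r_k}})\chi_vf$ is such a solution, and the same bound holds for the expectation in \eqref{vol}. Increase $k_1$ so that $p_{k_1}^{1/5}\le L^{-200}$, and take $r=r_{k_1}$. This gives \eqref{vol}, and summation over $k$ gives \eqref{tail}.

The function $\tau$ thus decays faster than any power. By H\"older's inequality and the a priori bound, so does $\E|G(x,y)|^{s}$ for small $s$, uniformly in $\eta$. For uniformly distributed site energies, such decay implies exponential decay \cite[Sec.~4]{ASFH}.
\end{proof}

We can now compare two infinite systems.

\begin{lemma}\label{two}
Let two models have level $n$, and let $|\lambda|\le L$. If one of them has $\xi\le L^{1/200}$, then both are localized at $\lambda$, and their lengths $\xi_{j,q}$ differ by at most $L^{-1/2}$.
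\end{lemma}

\begin{proof}
Let the first model satisfy the hypothesis. By Markov's inequality, the cells with $|v|>2\xi$ carry at most half of $\sum\tau$. Since $\tau\le1$, we obtain $\sum\tau\lesssim(1+\xi)^3$ and
\begin{equation}\label{hyp}
 \sum_v|v|^{100}\tau(v)\le L .
\end{equation}
Couple both models to the same $\zeta$, fix $\eta$, and put $\Lambda=\Lambda_L$. The resolvents are symmetric, so $\|\chi_vG\chi_0\|=\|\chi_0G\chi_v\|$. By \eqref{hyp}, the first model has
\[
 \sum_{|v|\ge0.3L}\|\chi_vG\chi_0\|\le L^{-87}
\]
outside an event of probability $O(L^{-12})$. By Lemma~\ref{tools}(ii), the spectrum of $\cH^0_\Lambda$ has distance at least $L^{-40}$ from $\lambda$ outside an event of probability $O(L^{-14})$. Exclude these events and the exceptional events of Lemmas~\ref{compare} and \ref{tools}(i). Then $\|G_\Lambda\|\le2L^{40}$.

Let $\theta$ be a cutoff that drops from $1$ to $0$ between the radii $0.8L$ and $0.9L$. Use the identity $\theta G=G_\Lambda\theta+G_\Lambda[\cH,\theta]G$ and Lemma~\ref{tools}(iii), with $S$ the shell between $0.7L$ and $0.95L$. This gives
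\begin{equation}\label{shell}
 \|\chi_vG_\Lambda\chi_0\|\lesssim L^{-87}(1+L\cdot L^{40})\lesssim L^{-46}
 \qquad(0.3L\le|v|\le0.6L).
\end{equation}
As $\delta^{1/50}=L^{-200}$, Lemma~\ref{compare}(ii) transfers \eqref{shell} to the second model.

Now let $\theta$ drop between $0.4L$ and $0.5L$. In either model a solution on $\Lambda$ satisfies $\theta\psi=G_\Lambda[\cH,\theta]\psi$. Lemma~\ref{tools}(iii) and \eqref{shell} give
\begin{equation}\label{good}
 \|\chi_0\psi\|\lesssim L\cdot L^3L^{-46}\cdot L^{3/2}\max_{|v|\le L}\|\chi_v\psi\| .
\end{equation}
Both models therefore satisfy the hypothesis of Lemma~\ref{msa}.

Let $r$ be the radius given there. Apply \eqref{vol}, then Lemma~\ref{compare}(ii) on $\Lambda_r$, and Lemma~\ref{tools}(ii) with $d=\delta^{1/25}=L^{-400}$. The two functions $\tau$ differ by $O(L^{-194})$ for $|v|\le r$. With \eqref{tail}, the numerators and the denominators in the definition of $\xi_{j,q}^q$ differ by $O(L^{-91})$. The denominators are at least $1$, and the numerator of the first model is at most $L$. So the values of $\xi_{j,q}^q$ differ by $O(L^{-90})$. Taking $q$th roots, with $q\le100$, proves the lemma.
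\end{proof}

\begin{proof}[Proof of the theorem]
The models $X_{l-1}$ and $X_l$ both have level $l$, and $\sum_{l\ge n}L_l^{-1/2}\le2L_n^{-1/2}$. Fix $\lambda$. If $\liminf_l\xi(X_l)<\infty$, Lemma~\ref{two} applies successively from some index on, and each $\xi_{j,q}(X_l)$ converges. The limit is independent of $j$, because $X_l$ is isotropic. Call it $\Xi_q(\lambda)$. Otherwise set $\Xi_q(\lambda)=\infty$.

Take $c=1/(8\cdot10^6N)$, so that $a^{-c}\le L_n^{1/400}$ at level $n$. For a given model of level $n$, consider the sequence consisting of this model followed by $X_n,X_{n+1},\dots$. If $\xi\le a^{-c}$, apply Lemma~\ref{two} forward along the sequence. If $\Xi_{100}(\lambda)\le a^{-c}$, apply it backward, starting from an arbitrarily distant member. In both cases the accumulated error is at most $2L_n^{-1/2}\le a^c$, so the hypothesis of the lemma is preserved at each step. This proves localization and \eqref{main}.

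Finally, let $\lambda$ be very negative, and choose $n$ with $L_n^{1/2}\le-\lambda\le L_n$. For $X_n$, Lemma~\ref{tools}(i) gives $\cH_\Lambda-\lambda\ge L_n^{1/2}/2$ with high probability. Conjugation by $e^f$, where $f$ is the distance to the cell $0$, changes the real part of $\cH_\Lambda$ by $O(1)$. Hence $\|\chi_vG_\Lambda\chi_0\|\lesssim e^{-|v|/2}$. This implies \eqref{shell} and \eqref{good}. Lemma~\ref{msa} then gives $\xi(X_n)=O(1)$, and forward iteration of Lemma~\ref{two} shows that $\Xi_q(\lambda)$ is finite.
\end{proof}

To conclude, the agreement between anisotropic and isotropic systems found numerically in \cite{MRSU,MRS} is exact at the band edge in the limit of weak disorder. It holds for the whole energy dependence of the infinite-volume localization lengths, in every direction, with corrections bounded by a power of $W$. The hoppings enter only through the energy shift $E_*$, the energy unit $W^4/(144\,t_xt_yt_z)$, and the length units $\sqrt{t_j}/a$. Our constant $c$ is very small, so the result is asymptotic and gives no error bar for existing data. It remains open to show that $\Xi_q$ diverges at a finite $\lambda_c$, to compute its exponent, and to extend the comparison to the critical point itself at fixed $W$.

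\end{document}
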